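\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\eul}{\operatorname{eul}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}

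\begin{document}

\title{An Index Theorem on the Inertia Space of a Compact Lie Group Action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kawasaki's index formula from locally free actions to arbitrary actions of a compact Lie group on a closed manifold. The invariant index of a transversally elliptic operator is a finite sum of integrals of characteristic forms, taken over orbifolds that make up an open dense part of the inertia space. Nothing is assumed about the isotropy groups, and no eta invariants occur. As a consequence, we obtain a formula of the same kind for the basic index of a Dirac-type operator on any Riemannian foliation of a closed manifold.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec-Intro}

Suppose that a compact Lie group $G$ acts on a closed manifold $M$, and consider an invariant operator on $M$ which is elliptic in the directions transverse to the orbits. By a theorem of Atiyah and Singer \cite{Atiyah}, its restriction to invariant sections is Fredholm. The index of this restriction, the \emph{invariant index}, is the index of the operator regarded as an operator on the orbit space $X=G\backslash M$. If all isotropy groups are finite, then $X$ is an orbifold, and Kawasaki \cite{Kawasaki} computed the invariant index as an integral over the inertia orbifold of $X$; see also \cite{Vergne96}.

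For a general action, the inertia orbifold is replaced by the \emph{inertia space}
\[
  \Lambda X=G\backslash\Lambda M,\qquad
  \Lambda M=\{(g,x)\in G\times M\mid gx=x\}.
\]
Farsi, Pflaum and Seaton \cite{FPS} gave this space an explicit Whitney stratification and a de Rham theory. The first motivation they name is the role of the inertia orbifold in index theory, and an index theorem beyond the orbifold case is also among the goals stated by Pflaum, Posthuma and Tang \cite{PPT}. Kawasaki's formula does not carry over as it stands. The strata of $\Lambda X$ are not compact, they extend in the direction of the group, and his integrand acquires poles.

Several formulas of a different nature are known. Berline and Vergne \cite{BV} and Paradan and Vergne \cite{PV} describe the germs of the index, which is a distribution on $G$, by oscillatory integrals. De Concini, Procesi and Vergne \cite{DPV13} and Vergne \cite{Vergne16} recover its Fourier coefficients as limits of values of piecewise polynomial functions. Br\"uning, Kamber and Richardson \cite{BKR10,BKR11} write the invariant index as a sum over blow-ups of the strata of $M$, with terms that involve eta invariants. They apply this to the basic index of a Riemannian foliation, whose computation had been asked for by El Kacimi-Alaoui \cite{ElKacimi}. Gorokhovsky and Lott \cite{GL} found a local formula for the basic index under hypotheses which include that the Molino sheaf is abelian. For circle actions, a related Riemann--Roch formula on singular symplectic quotients is due to Delarue, Ioos and Ramacher \cite{DIR}.

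In this paper we prove an index formula of Kawasaki's type for every compact group, every action on a closed manifold, and every transversally elliptic operator. We single out finitely many disjoint open subsets of $\Lambda X$, each of them an orbifold, whose union is dense. Theorem \ref{thrm-Index} states that the invariant index is the sum of the integrals of Kawasaki's form over these subsets, once that form is regularized as follows. A generic vector in the Lie algebra of a maximal torus is split into two orthogonal parts. The part along the isotropy group moves the group variable off the poles. The other part moves the covector variable, which makes the support compact. Averaging over the vector removes this choice. The formula contains Kawasaki's theorem, and also the Atiyah--Segal--Singer formula integrated over $G$. For Riemannian foliations it gives Corollary \ref{cor-Basic}, with no condition on the Molino sheaf.

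The proof builds on the following earlier ideas. The generators of the symbol group of a torus action are Atiyah's \cite[Lecture 8]{Atiyah}. Moving the level of a moment map to a generic value is the shift desingularization of \cite{MS}. The orthogonal splitting of a generic vector comes from Paradan's localization method \cite{Paradan}; for linear torus actions it appears, at the level of multiplicity functions, in \cite{DPV10}. The Euler class of the flag manifold enters as in Martin's integration formula \cite{Martin}, and we use a transfer argument in the style of Becker and Gottlieb \cite{BG}. The new steps are Proposition \ref{prop-Torus}, which reads off from a symbol its components with respect to Atiyah's generators, and Lemma \ref{lem-Vanishing}, which removes the terms that do not belong to open parts of $\Lambda X$. We treat only groupoids that are Morita equivalent to an action of a compact group. The case of a general proper Lie groupoid is not settled here.

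Section \ref{sec-Prelim} collects the properties of the index that we use. In Section \ref{sec-Sheets} we describe the open pieces of the inertia space. In Section \ref{sec-Formula} we state the index formula, illustrate it with examples, and prove it. Section \ref{sec-Foliations} contains the application to foliations.

\section{Preliminaries}
\label{sec-Prelim}

In this section we fix notation and recall known results on transversally elliptic symbols. Our main reference is \cite{Atiyah}.

Let $G$ be a compact Lie group, with an invariant inner product on its Lie algebra $\fg$, and let $M$ be a $G$-manifold. For $A\in\fg$ let $A_M$ be the vector field with flow $\exp(uA)$. The \emph{moment map} $\mu\colon T^*M\to\fg$ is defined by $\langle\mu(\xi),A\rangle=\xi(A_M)$. It maps $T^*_xM$ onto $\fg_x^\perp$, where $\fg_x$ is the isotropy algebra of $x$. We put $T^*_GM=\mu^{-1}(0)$. For a subset $c\subseteq G$ we identify the cotangent bundle of the fixed point manifold $M^c$ with $(T^*M)^c$.

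A \emph{symbol} is a smooth equivariant homomorphism $\sigma\colon E^+\to E^-$ of complex vector bundles on $T^*M$. Its \emph{support} is the set where it is not invertible. The product $\sigma\odot\sigma'$ of two symbols is supported on the intersection of their supports. We call $\sigma$ \emph{transversally elliptic} if its support has compact intersection with $\mu^{-1}(B)$ for every closed ball $B\subset\fg$ about the origin. If $M$ is closed, the principal symbol of a transversally elliptic operator, smoothed near the zero section, has this property, because it is invertible for large $\xi$ in a cone $|\mu(\xi)|\le\delta|\xi|$. All $K$-groups have compact supports.

\begin{lemma}
\label{lem-Ball}
For every ball $B$ as above, the restriction map $K_G(\mu^{-1}(B))\to K_G(T^*_GM)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $B'\subset B$ be a smaller ball. Rescaling covectors gives a proper equivariant homotopy inverse of the inclusion $\mu^{-1}(B')\subset\mu^{-1}(B)$. Since $T^*_GM$ is the intersection of the sets $\mu^{-1}(B')$, the claim follows from the continuity of equivariant $K$-theory \cite{Segal}.
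\end{proof}

Next we introduce characteristic forms. Let a torus $T$ act on a manifold $P$ in such a way that all points have the same isotropy algebra $\fs$, and put $S=\exp\fs$. Then $P/T$ is the orbifold quotient by $T/S$. Integrals over it carry the usual weight, the reciprocal of the order of the generic stabilizer.An invariant connection on an equivariant bundle $E\to P$ is called \emph{basic} if its covariant derivative along $A_P$ equals the Lie derivative for all $A\in\fs^\perp$. Basic connections exist, since any invariant connection can be corrected by means of a connection form of $P$. The curvature $R$ of a basic connection is horizontal. Suppose that $c$ is a coset of $S$ which acts trivially on $P$. For $t$ in the subset $c\exp(i\fs)$ of the complexified torus, we then obtain closed forms on $P/T$,
\[
  \ch_t(E)=\tr\big(t\,e^{iR/2\pi}\big),\qquad
  D_t(V)=\ch_t\big(\lambda_{-1}V_\C\big).
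\]
Here $V$ is a real bundle, $V_\C$ is its complexification, and $\lambda_{-1}$ is the alternating sum of the exterior powers. For a bundle map $\sigma\colon E^+\to E^-$ we put $\ch_t(\sigma)=\ch_t(E^+)-\ch_t(E^-)$, using connections for which $\sigma$ is parallel outside a small neighborhood of its support. Todd forms $\Td$ and Euler forms $\eul$ are likewise taken with respect to basic connections. Cotangent bundles are oriented by $\sum d\xi_j\wedge dx_j$, so that no sign appears in the Atiyah--Singer formula.

For a Euclidean bundle $V$ let $e_V(v)\colon\wedge^{\mathrm{even}}V_\C\to\wedge^{\mathrm{odd}}V_\C$ be the de Rham symbol. If $V$ is oriented of rank $2n$ with Thom class $U_V$, then in cohomology
\begin{equation}
\label{eq-deRham}
  \ch(e_V)\,\Td(V_\C)=(-1)^n\,U_V\,\eul(V).
\end{equation}
One checks this in the universal case by restricting to the zero section.

The index $\ind_G\sigma$ of a class $\sigma\in K_G(T^*_GM)$ is a formal sum of irreducible representations with finite multiplicities. We write $\ind^G\sigma$ for the multiplicity of the trivial representation. We use the following five properties.

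\begin{enumerate}[({I}1)]
\item \emph{Excision} \cite[Lecture 3]{Atiyah}. Extension by zero from an invariant open subset preserves the index. In particular, the index is defined on open manifolds.

\item \emph{Products} \cite[Lecture 3]{Atiyah}. If $\sigma'$ is an elliptic symbol on a closed $G$-manifold $M'$, then the product symbol on $M\times M'$ has index $\ind_G\sigma\otimes\ind_G\sigma'$.

\item \emph{Induction} \cite[Lecture 4]{Atiyah}. Let $G$ be a closed subgroup of a compact Lie group $G'$, and let $M'=G'\times_GM$. Restriction to $M$ is an isomorphism $K_{G'}(T^*_{G'}M')\to K_G(T^*_GM)$, and it carries $\ind^{G'}$ to $\ind^G$.

\item \emph{Atiyah's pushed symbols} \cite[Lectures 3 and 8]{Atiyah}, \cite[Sec.~5]{Paradan}. Let $T$, $P$, $\fs$ be as above. Let $N\to P$ be an equivariant Euclidean bundle on whose fibers an element $\beta\in\fs$ acts invertibly. Denote by $N^+$ the bundle $N$ with the complex structure $\beta(-\beta^2)^{-1/2}$. Its weights are positive on $\beta$; let $r$ be its complex rank.

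Using a basic connection, write the points of $T^*N$ as $(\xi,v,\eta)$ with $\xi\in T^*P$ and $v,\eta\in N$. The moment map $\mu_N$ has $\fs^\perp$-component $\mu_P(\xi)$, and $\langle\mu_N,A\rangle=\langle\eta,Av\rangle$ for $A\in\fs$. Let $b$ be Clifford multiplication by $\eta+\beta v$, from $\wedge^{\mathrm{even}}N^+$ to $\wedge^{\mathrm{odd}}N^+$. Then
\begin{equation}
\label{eq-Sign}
  \langle\mu_N,\beta\rangle=-|\beta v|^2\quad\text{on the support of }b.
\end{equation}
Hence for $\tau\in K_T(\mu_P^{-1}(B))$ the product $\tau\odot b$ has compact support in $\mu_N^{-1}(B)$. Its index is
\[
  \ind_T(\tau\odot b)=(-1)^r\sum_{k\ge0}\ind_T\big(\tau\otimes\det N^+\otimes\Sym^kN^+\big).
\]
For instance, the symbol $\eta+iv$ on $\C$ has index $-(t+t^2+\cdots)$.

\item \emph{Kawasaki's formula} \cite{Kawasaki,Vergne96}. If $T$ acts locally freely on $P$ and $\tau\in K_T(T^*_TP)$, then
\[
  \ind^T\tau=\sum_{\gamma\in T}\int_{T^*(P^\gamma/T)}
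  \frac{\ch_\gamma(\tau)\,\Td(TP^\gamma_\C)}{D_\gamma(N_\gamma)},
\]
where $N_\gamma$ is the normal bundle of $P^\gamma$ in $P$.
\end{enumerate}

\section{The Sheets of the Inertia Space}
\label{sec-Sheets}

From now on $M$ is closed. Embed $G$ in a connected compact Lie group $G'$, for example a unitary group, and let $M'=G'\times_GM$. Then $\Lambda M'=G'\times_G\Lambda M$, so the two actions have the same inertia space. By (I3) they also have the same symbols and the same invariant indices. We therefore assume, without loss of generality, that $G$ is \emph{connected}. The isotropy groups remain arbitrary.

Fix a maximal torus $T$ with Lie algebra $\ft$ and Weyl group $W$. For a subalgebra $\fs\subseteq\ft$ put
\[
  M_\fs=\{x\in M\mid\ft_x=\fs\}.
\]
A \emph{sector} is a pair $(c,F)$ such that, for some $x\in M$, the set $c$ is a connected component of the isotropy group $T_x$ and $F$ is the component of $M^c$ containing $x$. Since $M$ is compact, there are finitely many sectors, and $W$ permutes them.

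Given a sector, we use the following notation. The set $c$ is a coset of a subtorus $S$ with Lie algebra $\fs$, and $F_\fs=F\cap M_\fs$ is a nonempty open subset of $F$. We write $N_F$ for the normal bundle of $F$ in $M$. We let $Z_c$ be the identity component of the centralizer of $c$ in $G$, with Lie algebra $\fz$ and Weyl group $W_c$. The group $Z_c$ acts on $F$, and $S$ is central in it. There are orthogonal decompositions
\[
  \fg=\fz\oplus\fm,\qquad \fz=\ft\oplus\fr .
\]

\begin{definition}
A sector $(c,F)$ is called a \emph{sheet} if the set
\[
  F^\circ=\{x\in F\mid\fg_x\cap\fz=\fs\},
\]
on which $Z_c/S$ acts locally freely, is not empty.
\end{definition}

For a sheet, the principal orbit theorem shows that $F^\circ$ is open in $F$ and that its complement is a finite union of invariant submanifolds of positive codimension. Let $c^\circ$ be the set of $t\in c$ that fix no nonzero vector of $\fm$ or of $N_F$. It is obtained from $c$ by removing the level sets $\{\chi=1\}$ of finitely many characters that are not identically $1$ on $c$. Hence it is open and of full measure in $c$. Finally, let $\Gamma_{c,F}$ be the stabilizer of $(c,F)$ in $G$ divided by $Z_c$, and let $\Lambda_{c,F}$ be the image of $c^\circ\times F^\circ$ in $\Lambda X$.

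\begin{proposition}
\label{prop-Sheets}
For each sheet, the set $\Lambda_{c,F}$ is open in $\Lambda X$, and it is the quotient of the orbifold $c^\circ\times(F^\circ/Z_c)$ by $\Gamma_{c,F}$. The group $\Gamma_{c,F}$ has order $|W_{c,F}|/|W_c|$, where $W_{c,F}$ is the stabilizer of $(c,F)$ in $W$. Two sheets give the same subset of $\Lambda X$ if they are conjugate under $W$, and disjoint subsets otherwise. The union of the $\Lambda_{c,F}$ is dense.
\end{proposition}
\begin{proof}
Let $(t,x)\in c^\circ\times F^\circ$. The space $\fg_x^t$ of $t$-fixed vectors in $\fg_x$ is $\fg_x\cap\fz=\fs$. Let $(g,y)\in\Lambda M$ be close to $(t,x)$. After moving $(g,y)$ slightly along its orbit, we may assume that $y$ lies in a linear slice at $x$, so that $g\in G_x$. Now apply the slice theorem to the conjugation action of $G_x$. After a further small move, $g=t\exp A$ with $A\in\fg_x^t=\fs$ small. Thus $g\in c^\circ$. The fixed space of $g$ in $T_xM$ is therefore $T_xF$, and so $y\in F^\circ$. This proves that $\Lambda_{c,F}$ is open.

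Suppose that $g\in G$ maps $(t,x)$ to a point $(t',x')$ of the corresponding set for a sheet $(c',F')$. Then $g$ maps $\fs=\fg_x^t$ to $\fs'=\fg_{x'}^{t'}$, and hence maps $(c,F)$ to $(c',F')$. Both $T$ and $gTg^{-1}$ are maximal tori of $Z_{c'}$, so $g\in Z_{c'}N_G(T)$. It follows that the two sheets are conjugate under $W$. Taking $(c',F')=(c,F)$ gives the description of $\Lambda_{c,F}$ as a quotient, and shows that $\Gamma_{c,F}\cong W_{c,F}/W_c$.

For density, let $(g,x)\in\Lambda M$. By \cite[IV.4.2]{BtD}, there is a Cartan subgroup $C$ of $G_x$ that contains $g$ and whose component group is generated by the class of $g$. The topological generators of $C$ are dense in the component $c$ of $g$. Let $t\in c$ be one of them. After conjugation we may assume $t\in T$, so that $C\subseteq T_x$. Since $C$ has finite index in its normalizer in $G_x$, its Lie algebra $\fs$ equals $\fg_x^t$. As $\fs\subseteq\ft_x\subseteq\fg_x^t$, the set $c$ is a component of $T_x$. If $F$ is the component of $M^c$ through $x$, then $x\in F^\circ$. Moreover $t\in c^\circ$, because $t$ generates $C$ topologically.
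\end{proof}

Thus the sheets are governed by the Cartan subgroups of the isotropy groups, as is the stratification constructed in \cite{FPS}.

\section{The Index Formula}
\label{sec-Formula}

We define the contribution of a sheet and state Theorem \ref{thrm-Index} in Subsection \ref{subsec-Statement}. Examples follow in Subsection \ref{subsec-Examples}. In Subsection \ref{subsec-Torus} we prove a localization result for torus actions, from which the theorem is derived in Subsection \ref{subsec-Proof}.

\subsection{The Contribution of a Sheet}
\label{subsec-Statement}

Let $\mathcal S$ be the finite set consisting of $\ft$ and the isotropy algebras $\ft_x$, $x\in M$. For $\eps\in\ft$ and $\fs\in\mathcal S$ write
\[
  \eps=\eps_\fs+\eps_\fs^\perp,\qquad \eps_\fs\in\fs,\quad \eps_\fs^\perp\in\fs^\perp .
\]
We call $\eps$ \emph{generic} if it is a regular element of $\fg$ and $\eps_\fs\ne\eps_{\fs'}$ whenever $\fs\subsetneq\fs'$ in $\mathcal S$. This excludes finitely many proper subspaces of $\ft$. A generic $\eps$ has the following two properties.

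\begin{enumerate}[(G1)]
\item If $x\in M^S$, where $S=\exp\fs$, and $\eps_\fs^\perp$ is orthogonal to $\ft_x$, then $x\in M_\fs$. Indeed, $\ft_x\supseteq\fs$ and $\eps_{\ft_x}=\eps_\fs$.
\item The element $\eps_\fs$ acts invertibly on the normal bundle $N_\fs$ of $M_\fs$ in $M$. Indeed, a nonzero normal vector annihilated by $\eps_\fs$ would have an isotropy algebra $\fs'\subsetneq\fs$ that belongs to $\mathcal S$ and satisfies $\eps_{\fs'}=\eps_\fs$.
\end{enumerate}

Fix a generic $\eps$ and a sector $(c,F)$. The moment map of $G$ takes $T^*F$ into $\fk=\fz\cap\fs^\perp$, which we identify with the Lie algebra of $Z_c/S$. Put
\[
  \widetilde Y=\{\xi\in T^*F\mid\mu(\xi)=\eps_\fs^\perp\},\qquad
  Y_{c,F}=\widetilde Y/T .
\]

\begin{lemma}
\label{lem-Level}
The set $\widetilde Y$ lies over $F_\fs$ and is a regular level set of $\mu\colon T^*F\to\fk$, so that $Y_{c,F}$ is an orbifold. If $(c,F)$ is a sheet, then the part $Y^\circ$ of $Y_{c,F}$ lying over $F^\circ$ is open and of full measure. It is an orbibundle over $T^*(F^\circ/Z_c)$ with fiber the flag manifold $Z_c/T$, and its vertical tangent bundle is the bundle associated with $\fr$.
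\end{lemma}
\begin{proof}
Let $\xi\in\widetilde Y$ lie over $x$. Since $\mu(\xi)$ is orthogonal to $\ft_x$, property (G1) gives $x\in F_\fs$. Restrict $\mu$ to the part of $T^*F$ over the orbit $Z_cx$. The image of the differential of this restriction at $\xi$ contains $\fz\cap(\fg_x\cap\fz)^\perp$, which comes from the fiber directions. It also contains $[\fz,\eps_\fs^\perp]=[\fz,\eps]=\fr$, which comes from the group directions. A vector of $\fz$ orthogonal to both spaces lies in $\ft_x=\fs$. So the restriction is a submersion to $\fk$ at $\xi$.

It follows that $\widetilde Y$ is a regular level set, and that the projection $\widetilde Y\to F$ is transverse to all $Z_c$-orbits. For a sheet, the preimage of $F\smallsetminus F^\circ$ is therefore a finite union of submanifolds of positive codimension.

Let $\theta$ be a $\fk$-valued connection form on $F^\circ$. The translation $\xi\mapsto\xi-\langle\eps_\fs^\perp,\theta\rangle$ identifies the part of $\widetilde Y$ over $F^\circ$ with $T^*_{Z_c}F^\circ$, equivariantly for $T$. Hence $Y^\circ\cong T^*_{Z_c}F^\circ/T$, which fibers over $T^*_{Z_c}F^\circ/Z_c=T^*(F^\circ/Z_c)$ as claimed.
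\end{proof}

Choose an orientation of $\fr$. For a sheet, give $Y^\circ$ the product of the resulting orientation of the fibers and the orientation of $T^*(F^\circ/Z_c)$. We will see in Subsection \ref{subsec-Proof} that this orientation extends to $Y_{c,F}$. The form $\eul(\fr)/|W_c|$ has integral $1$ along the fibers of $Y^\circ$, because $Z_c/T$ has Euler characteristic $|W_c|$.

Let $\sigma$ be a transversally elliptic symbol on $M$. For $t\in c\exp(i\eps_\fs)$ we define \emph{Kawasaki's form} on $Y_{c,F}$ by
\begin{equation}
\label{eq-Form}
  \mathcal K_t(\sigma)=\ch_t(\sigma)\,
  \frac{\Td(TF_\C)}{\Td(\fz_\C)}\,\frac{D_t(\fm)}{D_t(N_F)} .
\end{equation}
The denominator $D_t(N_F)$ is invertible. Indeed, over $F_\fs$ the bundle $N_F$ is the sum of $N_\fs$ and the normal bundle of $F_\fs$ in $M_\fs$. On the first summand the eigenvalues of $t$ have modulus different from $1$, by (G2). On the second, $S$ acts trivially and $c$ has no nonzero fixed vector. The form \eqref{eq-Form} has compact support, since $\widetilde Y$ is closed and $\mu$ is bounded on it.

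The \emph{contribution} of a sheet is
\begin{equation}
\label{eq-Contribution}
  I_{c,F}(\sigma,\eps)=\int_c\int_{Y_{c,F}}
  \mathcal K_{t\exp(i\eps_\fs)}(\sigma)\,\frac{\eul(\fr)}{|W_c|}\;dt,
\end{equation}
where $dt$ is the translation invariant probability measure on $c$. It does not depend on the connections or on the orientation of $\fr$.

\begin{theorem}
\label{thrm-Index}
Let $G$ be a compact connected Lie group, $M$ a closed $G$-manifold, and $\sigma$ a transversally elliptic symbol on $M$. For every generic $\eps\in\ft$,
\begin{equation}
\label{eq-Index}
  \ind^G\sigma=\sum_{(c,F)}\frac{|W_c|}{|W|}\,I_{c,F}(\sigma,\eps),
\end{equation}
where the sum runs over the sheets. Each $I_{c,F}(\sigma,\eps)$ is a locally constant function of the generic vector $\eps$. If $I_{c,F}(\sigma)$ denotes its mean value over the unit ball of $\ft$, then
\begin{equation}
\label{eq-IndexMean}
  \ind^G\sigma=\sum_{\Lambda_{c,F}}\frac{1}{|\Gamma_{c,F}|}\,I_{c,F}(\sigma),
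\end{equation}
with one term for each of the open subsets $\Lambda_{c,F}$ of the inertia space.
\end{theorem}

Disconnected groups are covered by the reduction made at the start of Section \ref{sec-Sheets}. The multiplicity of an irreducible representation $V$ in $\ind_G\sigma$ is obtained by applying the theorem to $\sigma\otimes V^*$.

\begin{remark}
\label{rem-Local}
By Lemma \ref{lem-Level}, the integral \eqref{eq-Contribution} may be taken over $c^\circ\times Y^\circ$, where it converges absolutely. Integrating along the flag manifolds and the cotangent fibers leaves a density on $c^\circ\times(F^\circ/Z_c)$, which is a finite orbifold cover of $\Lambda_{c,F}$. The value of this density at a point depends only on the symbol and the connections near the corresponding orbit. In this sense the formula is local on $\Lambda X$.

Moreover, the shift of the covector matters only near the singular part of $F$. Let $C\subseteq F^\circ$ be compact and invariant, and let $f$ be an invariant cutoff function on $F^\circ$ that equals $1$ near $C$. On $T^*F$ the symbol $\sigma(\xi)$ is homotopic to $\sigma(\xi-f\langle\mu(\xi),\theta\rangle)$. Use the latter, together with connections that are basic for $\fk$ over $C$. Then, over $C$, the form \eqref{eq-Form} is pulled back from $T^*(F^\circ/Z_c)$ and the Euler form integrates out. What remains is Kawasaki's integrand for the orbifold $F^\circ/Z_c$, with normal factor $D_t(\fm)/D_t(N_F)$.
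\end{remark}

\subsection{Examples of the Formula}
\label{subsec-Examples}

\subsubsection{Locally Free Actions}

Here every $c$ is a point and $F^\circ=F$. The sets $\Lambda_{c,F}$ are the connected components of the inertia orbifold. Taking $C=F$ in Remark \ref{rem-Local}, we see that \eqref{eq-IndexMean} is Kawasaki's formula.

\subsubsection{Elliptic Operators}

If $\sigma$ has compact support and $\eps$ is scaled to be large, then $\widetilde Y$ misses the support unless $\fs=\ft$. Only the sheets $(T,F)$ remain, with $F$ a component of $M^T$, and
\begin{equation}
\label{eq-Weyl}
  \ind^G\sigma=\frac1{|W|}\sum_{F\subseteq M^T}\int_{T\exp(i\eps)}\int_{T^*F}
  \ch_t(\sigma)\,\Td(TF_\C)\,\frac{D_t(\fg/\ft)}{D_t(N_F)}\;dt .
\end{equation}
This is the Atiyah--Segal--Singer formula combined with Weyl's integration formula.

\subsubsection{Isotropy Groups of Maximal Rank}

Suppose that every $G_x$ is connected and has the same rank as $G$, as for the conjugation action of a simply connected group on itself. For a sheet and $(t,x)\in c^\circ\times F^\circ$, the algebra $\fs=\fg_x^t$ contains a maximal abelian subalgebra of $\fg_x$. Hence $c=T$. So \eqref{eq-Weyl} holds for \emph{all} transversally elliptic symbols.

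For instance, let $\mathrm{SO}(3)$ act on $\R^3$, which we regard as an open subset of $S^3$. The only sheet has $c=T$ and $F$ the axis of $T$. Since $N_F$ has fiber $\fg/\ft$, we obtain $\ind^G\sigma=\frac12\ind^T(\sigma|_{T^*F})$. The copy of the orbit space inside $\Lambda X$ is nowhere dense and contributes nothing.

\subsubsection{The Circle Acting on the Plane}

Let $S^1$ act on $\C\subset S^2$, and let $\sigma$ be the symbol $\eta-iv$ tensored with the character $t^k$. There are two sheets, $(S^1,\{0\})$ and $(\{1\},\C)$. The first contributes $\int t^k(1-t^{-1})^{-1}dt$, taken over the circle $|t|=e^{-\eps}$. The second contributes the index of the symbol $p+i(\eps/r-r)$ on the half-line $r>0$, where $p$ is the covector variable.

For $\eps>0$, the first term is $0$ if $k\ge0$ and $-1$ if $k<0$, and the second term is $1$. For $\eps<0$, the first term is $1$ if $k\geq0$ and $0$ if $k<0$, and the second term is $0$. Both choices give $\ind^G\sigma=1$ for $k\ge0$ and $\ind^G\sigma=0$ for $k<0$. The mean values in \eqref{eq-IndexMean} are $\pm\frac12$ and $\frac12$. Thus neither of the two shifts can be dropped.

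\subsection{A Localization Result for Torus Actions}
\label{subsec-Torus}

In this subsection only $T$ acts, and $\mu_T$ denotes its moment map. Fix a generic $\eps$ and a ball $B\subset\ft$ containing it. By Lemma \ref{lem-Ball}, we may regard each class in $K_T(T^*_TM)$ as a class on $\mu_T^{-1}(B)$. This identification commutes with extension by zero from open subsets.

For $\fs\in\mathcal S$ and $S=\exp\fs$ put
\[
  L_\fs=\{\xi\in T^*M^S\mid\mu_T(\xi)=\eps_\fs^\perp\}.
\]
This is a closed subset of $\mu_T^{-1}(B)$, and it lies over $M_\fs$ by (G1). If $\theta$ is an $\fs^\perp$-valued connection form on $M_\fs$, then translation by $\langle\eps_\fs^\perp,\theta\rangle$ is an equivariant diffeomorphism $T^*_TM_\fs\to L_\fs$. Restriction to $L_\fs$ therefore defines a homomorphism
\[
  \rho_\fs\colon K_T(T^*_TM)\longrightarrow K_T(T^*_TM_\fs).
\]
Note that $T^*_TM_\fs$ itself need not be closed in $T^*M$, so that the shift is needed to define $\rho_\fs$.

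In the other direction, identify $N_\fs$ with an invariant tubular neighborhood of $M_\fs$. By (G2) we may apply (I4) with $\beta=\eps_\fs$. Extending $\tau\odot b$ by zero gives Atiyah's homomorphism
\[
  \phi_\fs\colon K_T(T^*_TM_\fs)\longrightarrow K_T(T^*_TM),\qquad \tau\longmapsto\tau\odot b .
\]
Finally, with $r$ the rank of $N_\fs^+$, consider the formal series
\[
  \Theta_\fs=(-1)^r\det N_\fs^+\otimes\Sym N_\fs^+\otimes\Sym N_\fs^+ .
\]
It is the inverse of $\lambda_{-1}(N_\fs\otimes\C)$, expanded in weights that are positive on $\eps_\fs$. Each character of $S$ occurs in only finitely many of its terms.

\begin{proposition}
\label{prop-Torus}
The following statements hold.
\begin{enumerate}[\upshape(i)]
\item We have $\rho_\fs\phi_\fs(\tau)=\tau\otimes\lambda_{-1}N_\fs^+$, and $\rho_{\fs'}\phi_\fs=0$ for $\fs'\ne\fs$.
\item The images of the maps $\phi_\fs$ generate $K_T(T^*_TM)$.
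\item For every $\sigma\in K_T(T^*_TM)$,
\[
  \ind_T\sigma=\sum_{\fs\in\mathcal S}\ind_T\big(\rho_\fs(\sigma)\otimes\Theta_\fs\big).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
(i) The class $\phi_\fs(\tau)$ is supported over the tubular neighborhood $N_\fs$, where all isotropy algebras are contained in $\fs$. As $L_{\fs'}$ lies over $M_{\fs'}$, we have $\rho_{\fs'}\phi_\fs=0$ unless $\fs'\subseteq\fs$. If $\fs'\subsetneq\fs$, then on $L_{\fs'}$
\[
  \langle\mu_T,\eps_\fs\rangle=\langle\eps-\eps_{\fs'},\eps_\fs\rangle
  =|\eps_\fs-\eps_{\fs'}|^2>0 .
\]
By \eqref{eq-Sign}, the same function is nonpositive on the support of $b$. Hence $b$ is invertible on $L_{\fs'}$, and again $\rho_{\fs'}\phi_\fs=0$.

On $L_\fs$ we have $v=\eta=0$, so $b$ restricts to $\lambda_{-1}N_\fs^+$. The translations by $u\langle\eps_\fs^\perp,\theta\rangle$, $0\le u\le1$, form a proper homotopy of maps from $T^*_TM_\fs$ to $\mu_T^{-1}(B)\cap T^*M_\fs$. They identify the restriction of $\tau$ to $L_\fs$ with $\tau$.

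(ii) This is Atiyah's argument. List the elements $\fs_1,\dots,\fs_m$ of $\mathcal S$ in order of nonincreasing dimension, and let $U_j=\bigcup_{i\ge j}M_{\fs_i}$. Then $U_j$ is open, contains the tubular neighborhood $N_{\fs_j}$, and contains $M_{\fs_j}$ as a closed subset. The sequence
\[
  K_T(T^*_TU_{j+1})\longrightarrow K_T(T^*_TU_j)\longrightarrow
  K_T\big(T^*_TM|_{M_{\fs_j}}\big)
\]
is exact. The space on the right is the total space of the pullback of $N_{\fs_j}^+$ to $T^*_TM_{\fs_j}$. Setting $v=0$ in $\tau\odot b$ shows that $\phi_{\fs_j}$ followed by the second arrow is the Thom isomorphism. Thus $K_T(T^*_TU_j)$ is generated by the images of $K_T(T^*_TU_{j+1})$ and $\phi_{\fs_j}$. The claim follows by descending induction on $j$.

(iii) By (ii) we may assume that $\sigma=\phi_\fs(\tau)$. By (i), the right hand side is then $\ind_T(\tau\otimes\lambda_{-1}N_\fs^+\otimes\Theta_\fs)$. Since $\lambda_{-1}N_\fs^+\otimes\Sym N_\fs^+=1$, this equals
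\[
  (-1)^r\ind_T(\tau\otimes\det N_\fs^+\otimes\Sym N_\fs^+),
\]
which is $\ind_T\phi_\fs(\tau)$ by (I1) and (I4).
\end{proof}

\subsection{Proof of Theorem \ref{thrm-Index}}
\label{subsec-Proof}

The proof has three steps. In Lemma \ref{lem-Abelian} we pass from $G$ to $T$ by means of the de Rham symbol of the flag manifold. In Lemma \ref{lem-Sectors} we combine Proposition \ref{prop-Torus} with Kawasaki's formula, which gives a sum over all sectors. Lemma \ref{lem-Vanishing} then shows that only the sheets contribute.

Write $\fg=\ft\oplus\fq$ and $\mu=\mu_T+\mu_\fq$. The symbol
\[
  \widehat\sigma=\sigma\odot e_\fq(-\mu_\fq)
\]
is transversally elliptic for $T$, because $\mu=\mu_T$ on its support.

\begin{lemma}
\label{lem-Abelian}
We have $\ind^T\widehat\sigma=|W|\ind^G\sigma$.
\end{lemma}
\begin{proof}
The de Rham symbol of $G/T$ has equivariant index $|W|$ times the trivial representation. By (I2), its product with $\sigma$ is a symbol on $M\times G/T$ with invariant index $|W|\ind^G\sigma$. Now $M\times G/T\cong G\times_TM$. A covector $(\xi,\nu)$ at a point $(x,T)$, with $\nu\in\fq$, is annihilated by the moment map of $G$ exactly when $\mu_T(\xi)=0$ and $\nu=-\mu_\fq(\xi)$. So the isomorphism of (I3) takes the product symbol to $\widehat\sigma$.
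\end{proof}

For a sector $(c,F)$ put $L_{c,F}=(L_\fs\cap T^*F)/T$. As in Subsection \ref{subsec-Torus}, this orbifold is identified with $T^*(F_\fs/T)$, and we orient it accordingly. On $T^*F$ the map $\mu_\fq$ takes values in $\fr$. It defines a section $\mu_\fr$ of the bundle associated with $\fr$ over $L_{c,F}$. By Lemma \ref{lem-Level}, this section is transverse to zero and has zero set $Y_{c,F}$. Let $\dim\fr=2n$, and put
\begin{equation}
\label{eq-J}
  J_{c,F}=(-1)^n\int_c\int_{L_{c,F}}
  \mathcal K_{t\exp(i\eps_\fs)}(\sigma)\;\mu_\fr^*U_\fr\;\eul(\fr)\;dt .
\end{equation}
Here $\mathcal K$ is defined on $L_{c,F}$ by \eqref{eq-Form}. Its product with $\mu_\fr^*U_\fr$ has compact support, since $\mu$ is bounded on the support of the latter form.

\begin{lemma}
\label{lem-Sectors}
We have $\ind^T\widehat\sigma=\sum J_{c,F}$, where the sum runs over all sectors. Each $J_{c,F}$ is locally constant in $\eps$.
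\end{lemma}
\begin{proof}
Apply Proposition \ref{prop-Torus}(iii) to $\widehat\sigma$, and consider the term belonging to $\fs$. Since $S$ acts trivially on $M_\fs$, the invariant index of $\rho_\fs(\widehat\sigma)\otimes\Theta_\fs$ equals that of its $S$-invariant part. This part is a finite sum, so it is a class to which (I5) applies for the locally free action of $T/S$ on $M_\fs$. The elements of $T/S$ are cosets $c$ of $S$. The fixed set of $c$ in $M_\fs$ is the disjoint union of the sets $F_\fs$, taken over the sectors $(c,F)$.

Integration over $c$ annihilates every nontrivial character of $S$. Hence for an equivariant bundle $E$ with $S$-invariant part $E^S$,
\[
  \ch_c(E^S)=\int_c\ch_{t'}(E)\,dt,\qquad t'=t\exp(i\eps_\fs).
\]
The eigenvalues of $t'$ on $N_\fs^+$ have modulus less than $1$. So the series $\ch_{t'}(\Theta_\fs)$ converges, uniformly on compact sets, to $1/D_{t'}(N_\fs)$. Multiplying by the denominator in (I5), which comes from the normal bundle of $F_\fs$ in $M_\fs$, we get $1/D_{t'}(N_F)$. The sector $(c,F)$ therefore contributes
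\begin{equation}
\label{eq-Term}
  \int_c\int_{L_{c,F}}\frac{\ch_{t'}(\widehat\sigma)\,\Td(TF_\C)}{D_{t'}(N_F)}\;dt .
\end{equation}
We have $\fq=\fr\oplus\fm$, where $c$ acts trivially on $\fr$, and the $\fm$-component of $\mu$ vanishes on $T^*F$. Since $\fr$ has even dimension, its Thom class is unchanged by $\nu\mapsto-\nu$. By \eqref{eq-deRham}, in compactly supported cohomology,
\[
  \ch_{t'}(\widehat\sigma)=\ch_{t'}(\sigma)\,D_{t'}(\fm)\,
  \frac{(-1)^n\,\mu_\fr^*U_\fr\,\eul(\fr)}{\Td(\fr_\C)} .
\]
As $T$ acts trivially on $\ft$, we have $\Td(\fr_\C)=\Td(\fz_\C)$. So \eqref{eq-Term} equals $J_{c,F}$.

When $\eps$ moves along a path of generic vectors, the embedding $T^*_TM_\fs\to\mu_T^{-1}(B)$ with image $L_\fs$ moves by a proper homotopy, and the complex structure of $N_\fs^+$ stays the same. Thus the class $\rho_\fs(\widehat\sigma)\otimes\Theta_\fs$ does not change, and neither does its term in (I5).
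\end{proof}

\begin{lemma}
\label{lem-Vanishing}
If the sector $(c,F)$ is not a sheet, then $\eul(\fr)$ is exact on $F_\fs/T$. In particular, $J_{c,F}=0$.
\end{lemma}
\begin{proof}
The connected group $K=Z_c/S$ acts on the connected manifold $F$. Its maximal torus $T'=T/S$ acts locally freely on $F_\fs$, so the real cohomology of $F_\fs/T$ is $H^*_{T'}(F_\fs)$. Let $x_0\in F$ be a point on a principal $K$-orbit. By assumption its isotropy algebra $\fk_{x_0}$ contains an element $A_0\ne0$. Let $O\subset\fk$ be the adjoint orbit of $A_0$, and put
\[
  Q=\{(A,x)\in O\times F\mid A_F(x)=0\},\qquad q\colon Q\to F,\quad q(A,x)=x .
\]
The set $Q$ is a bundle over $O$ whose fiber is the zero set of $(A_0)_F$. So it is a closed $K$-invariant submanifold of $O\times F$. Its normal space $\nu$ at $(A,x)$ is the image of the action of $A$ on $T_xF$. Both $\nu$ and $T_AO=[\fk,A]$ are complex vector spaces, by the polar decomposition of the action of $A$. These complex structures are $K$-invariant. Hence $q$ is a proper map with an equivariant complex orientation, and it has a Gysin map $q_*$ in equivariant cohomology.

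Let $\omega$ be the total equivariant Chern class of the virtual bundle $TO-\nu$ on $Q$. We compute the degree zero part $\kappa\in H^0_K(F)=\R$ of $q_*\omega$ at the point $x_0$. The isotropy group of $x_0$ acts trivially on the slice. Therefore, for each $A\in O\cap\fk_{x_0}$, the infinitesimal action gives an exact sequence of complex vector spaces
\[
  0\longrightarrow[\fk_{x_0},A]\longrightarrow T_AO\longrightarrow\nu\longrightarrow0 .
\]
It follows that $O\times\{x_0\}$ is transverse to $Q$. The fiber $q^{-1}(x_0)=O\cap\fk_{x_0}$ is thus a compact manifold with tangent spaces $[\fk_{x_0},A]$. It is a nonempty finite union of adjoint orbits of the identity component of $K_{x_0}$, and $TO-\nu$ restricts to its complex tangent bundle. So $\kappa$ is the Euler characteristic of this fiber, which is positive.

Now restrict to $F_\fs$ and to the group $T'$. For a homogeneous class $a\in H^*_{T'}(F_\fs)$, the projection formula gives
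\[
  q_*(\omega\,q^*a)=\kappa a+\text{terms of higher degree}.
\]
Hence $q^*$ is injective on $H^*_{T'}(F_\fs)$.

On the other hand, the map that sends $(A,x)$ to the $\fr$-component of $A$ is a $T'$-equivariant section of $\fr$ over $q^{-1}(F_\fs)$. At a zero of this section, $A$ would be a nonzero element of the Lie algebra of $T'$ with $A_F(x)=0$. This is impossible, since $T'$ acts locally freely on $F_\fs$. Thus $q^*\eul(\fr)$ is zero in cohomology, and so is $\eul(\fr)$.

Finally, the inner integrand in \eqref{eq-J} is the product of $\eul(\fr)$ with a closed form of compact support. By Stokes' theorem, $J_{c,F}=0$.
\end{proof}

We can now finish the proof. Let $(c,F)$ be a sheet. Orient $Y_{c,F}$ so that its orientation, followed by that of its normal bundle $\fr$, is $(-1)^n$ times the orientation of $L_{c,F}$. The defining property of the Thom class turns \eqref{eq-J} into
\[
  J_{c,F}=\int_c\int_{Y_{c,F}}\mathcal K_{t\exp(i\eps_\fs)}(\sigma)\,\eul(\fr)\;dt .
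\]
We check that this orientation restricts to the one chosen on $Y^\circ$. The orbifold $F^\circ/T$ fibers over $F^\circ/Z_c$ with fiber $Z_c/T$, and $\mu_\fr$ is the covector coordinate dual to the fiber directions. If $x_j$ are oriented coordinates on the fiber with dual coordinates $\xi_j$, then
\[
  d\xi_1\,dx_1\cdots d\xi_{2n}\,dx_{2n}
  =(-1)^n\,dx_1\cdots dx_{2n}\,d\xi_1\cdots d\xi_{2n}.
\]
So the two orientations agree, and $J_{c,F}=|W_c|\,I_{c,F}(\sigma,\eps)$.

Lemmas \ref{lem-Abelian}, \ref{lem-Sectors} and \ref{lem-Vanishing} now give \eqref{eq-Index}, as well as the local constancy in $\eps$. The set of generic vectors is the complement of finitely many proper subspaces, so it has finitely many components, and the mean values $I_{c,F}(\sigma)$ exist. All constructions are natural under $N_G(T)$, and therefore
\[
  I_{w(c,F)}(\sigma,w\eps)=I_{c,F}(\sigma,\eps)\qquad\text{for }w\in W.
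\]
Hence conjugate sheets have the same mean value. The $W$-orbit of $(c,F)$ has $|W|/|W_{c,F}|$ elements. Averaging \eqref{eq-Index} over $\eps$, we find that the coefficient of $I_{c,F}(\sigma)$ is $|W_c|/|W_{c,F}|$. By Proposition \ref{prop-Sheets}, this number is $1/|\Gamma_{c,F}|$, and the $W$-orbits of sheets correspond to the sets $\Lambda_{c,F}$. This proves \eqref{eq-IndexMean} and completes the proof of Theorem \ref{thrm-Index}.

\section{The Basic Index of a Riemannian Foliation}
\label{sec-Foliations}

In this section we apply Theorem \ref{thrm-Index} to foliations. Let $\mathcal F$ be a Riemannian foliation of a closed manifold, and let $D$ be a basic Dirac-type operator, defined by a graded foliated Clifford module with a basic connection. By \cite{ElKacimi}, the restriction of $D$ to basic sections is Fredholm. Its index is the \emph{basic index} $\ind_{\mathrm b}D$.

We use the following reduction, which rests on Molino's structure theory; see \cite{ElKacimi,BKR10,BKR11}. Lift $\mathcal F$ to a bundle of orthonormal frames, with compact structure group $G$. The closures of the lifted leaves are the fibers of an equivariant fibration over a closed $G$-manifold $M$, and $G\backslash M$ is the space of leaf closures of $\mathcal F$. The operator $D$ induces a $G$-transversally elliptic operator on $M$ whose invariant index is $\ind_{\mathrm b}D$. Up to a factor $i$, its symbol is
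\[
  \sigma_D(\xi)=\sum_j\xi(H_j)\,\mathrm{cl}(e_j),
\]
where the $H_j$ are the images of the standard horizontal vector fields and $\mathrm{cl}(e_j)$ is Clifford multiplication by the vectors of the frame. After enlarging $G$ to a connected group as in Section \ref{sec-Sheets}, Theorem \ref{thrm-Index} gives the following.

\begin{corollary}
\label{cor-Basic}
For every Riemannian foliation of a closed manifold and every basic Dirac-type operator $D$,
\[
  \ind_{\mathrm b}D=\sum_{\Lambda_{c,F}}\frac1{|\Gamma_{c,F}|}\,I_{c,F}(\sigma_D),
\]
where the sum runs over the open pieces of the inertia space of the $G$-manifold $M$.
\end{corollary}

Each term is the mean value of the integrals \eqref{eq-Contribution} of characteristic forms. In contrast to \cite{BKR11}, no spectral invariant appears, and in contrast to \cite{GL}, the Molino sheaf need not be abelian.

\end{document}
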